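\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\p{\mathfrak{p}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rem}{rem}

\title{Counting number fields with a given subgroup in the class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count number fields of degree $n\geq 3$, with Galois group $S_n$ and discriminant at most $X$, whose class group contains a given group. For every $n$ and $\ell$ we show that $\gg X^{1/4}$ such fields have an ideal class of order $\ell$. The exponents in earlier general bounds, such as the exponent $1/(2\ell(n-1))$ of Bilu and Luca, tend to zero as $\ell$ or $n$ grows. For a fixed finite abelian group and any signature we obtain the exponent $\frac12-O(\frac1n)$, which agrees up to $O(\frac1n)$ with what is known for all $S_n$-fields together. We also give a quantitative form of Nakano's theorem on the $\ell$-rank, and count fields with a prescribed unramified extension or an infinite class field tower.
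\end{abstract}
\maketitle

\section{Introduction}
How often is the class number of a number field divisible by a given integer? The heuristics of Cohen, Lenstra and Martinet \cite{CM} suggest that this happens for a positive proportion of fields. In degree greater than two, however, the known general constructions reach only a very thin set. Here we construct much larger families.

Fix a signature $(r_1,r_2)$ with $n:=r_1+2r_2\geq 3$. An \emph{$S_n$-field} is a number field of degree $n$ whose Galois closure has group $S_n$. Let
\[
\mathcal F(X):=\{ S_n\text{-fields } K \text{ of signature } (r_1,r_2) \text{ with } |\disc K|\leq X\},
\]
with fields taken up to isomorphism. Throughout, $\epsilon>0$ is fixed, $X$ is sufficiently large, and implied constants may depend on all of the fixed data.

\begin{Theorem}\label{thm: quarter}
For all integers $n\geq 3$ and $\ell\geq 2$, the number of $S_n$-fields with $|\disc K|\leq X$ that have an ideal class of order $\ell$ is
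\[
\gg X^{\frac14+\frac1{4\ell}-\epsilon}.
\]
\end{Theorem}

In particular the exponent is bounded below by an absolute constant.

For imaginary quadratic fields, bounds with this feature go back to the construction of Ankeny and Chowla \cite{AC}. Murty \cite{Mu} and Soundararajan \cite{So} obtained exponents greater than $\frac12$ for every $\ell$. In arbitrary degree, Bilu and Luca \cite{BL} found
\begin{equation}\label{eq: BL}
\gg X^{\frac1{2\ell(n-1)}}
\end{equation}
totally real fields with class number divisible by $\ell$. Levin \cite{Le}, and Bilu and Gillibert \cite{BG}, counted fields with large $\ell$-rank, again with exponents that tend to $0$ as $\ell$ or $n$ grows. Other tools apply to special pairs $(n,\ell)$, such as total ramification when $\ell$ divides $n$, but we know of no earlier general bound with an exponent bounded away from $0$.

\subsection{All signatures, and higher rank}
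Azuhata and Ichimura \cite{AI} proved that infinitely many fields of signature $(r_1,r_2)$ have $(\Z/\ell\Z)^{r_2}$ in their class group, and Nakano \cite{Na} increased the rank to $r_2+1$. We obtain a count throughout this range.

\begin{Theorem}\label{thm: rank}
Let $\ell\geq 2$ and $1\leq \rho\leq r_2+1$. Then
\[
\#\{K\in\mathcal F(X):\ (\Z/\ell\Z)^{\rho}\hookrightarrow \Cl(K)\}\gg X^{\kappa-\epsilon},
\]
where
\[
\kappa:=\frac1{2n-2}\bigg(r_2+1-\rho+\frac{r_1+r_2+\rho-2}{\ell}\bigg).
\]
\end{Theorem}

If $\rho=1$ and $r_2=\lfloor n/2\rfloor$ then $\kappa\geq \frac14+\frac1{4\ell}$, with equality for odd $n$. This gives Theorem \ref{thm: quarter}. For Nakano's rank $\rho=r_2+1$ we get $\kappa=\frac1{2\ell}$ in every signature. For totally real fields this is $n-1$ times the exponent in \eqref{eq: BL}.

\subsection{Large degree}
We can do better when the degree is large compared to the group. If $A\cong\prod_i\Z/m_i\Z$, where each $m_i>1$ is a prime power, define
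\[
b(A):=\sum_i\max\{2,\varphi(m_i)\}.
\]

\begin{Theorem}\label{thm: half}
Let $A$ be a non-trivial finite abelian group and suppose that $n\geq b(A)+2$. Then, in every signature,
\[
\#\{K\in\mathcal F(X):\ A\hookrightarrow \Cl(K)\}\gg X^{\frac12-\frac{b(A)}{2n-2}-\epsilon}.
\]
\end{Theorem}

With no condition on the class group, the known lower bounds for the number of $S_n$-fields have exponent $\frac12+O(\frac1n)$; see Bhargava, Shankar and Wang \cite{BSW}. So the constant $\frac12$ in Theorem \ref{thm: half} cannot be increased without progress on that more basic problem. The expected exponent is $1$ in both problems, and we do not prove a positive proportion result.

\subsection{Unramified extensions and class field towers}
Theorem \ref{thm: half} is a special case of a result in which the group need not be abelian. Let $G$ be a non-trivial finite group. A \emph{split $G$-cover} is a Galois cover $Y\to\PP^1_\Q$ with group $G$, where $Y$ is a smooth, projective, geometrically connected curve, such that some rational point has $|G|$ distinct rational preimages.

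\begin{Theorem}\label{thm: unramified}
Suppose that there is a split $G$-cover with $b$ geometric branch points, and that $n\geq b+2$. Then, in every signature,
\[
\gg X^{\frac12-\frac{b}{2n-2}-\epsilon}
\]
fields $K\in\mathcal F(X)$ have a Galois extension with group $G$ that is unramified at all finite and infinite places.
\end{Theorem}

By the Golod--Shafarevich theorem \cite{Ro}, a field of degree $n$ has an infinite $2$-class field tower once its class group has $2$-rank at least $2+2\sqrt{n+1}$. Taking $A=(\Z/2\Z)^\rho$ with $\rho=\lceil 2+2\sqrt{n+1}\,\rceil$ in Theorem \ref{thm: half} gives the following.

\begin{Corollary}
For large $n$ and every signature, $\gg X^{\frac12-O(1/\sqrt n)}$ fields in $\mathcal F(X)$ have an infinite $2$-class field tower.
\end{Corollary}

\subsection*{Strategy and organization}
Let $\alpha$ be a root of $f\in\Z[x]$. If the leading coefficient of $f$ and the value $f(i)$ are $\ell$th powers then, under mild coprimality conditions, $(i-\alpha)$ is the $\ell$th power of a fractional ideal. If there are more independent relations of this kind than independent units, the class group has $\ell$-torsion. This is the mechanism of \cite{AI} and \cite{Na}, and the use of auxiliary primes to prove independence goes back to Yamamoto \cite{Ya}. For Theorem \ref{thm: unramified} we instead make $f$ a perfect power modulo the polynomial defining the branch locus. This is a version of the Chevalley--Weil method used in \cite{BG}.

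Our gain has two sources. First, we impose these requirements by interpolation and let the remaining coefficients vary, all on the same scale. Second, we show that very few of our polynomials define the same field once the leading and constant coefficients are fixed. So passing from polynomials to fields costs little.

In section \ref{sec: fields} we bound the repetitions among the fields, and in section \ref{sec: local} we construct the congruence conditions. Section \ref{sec: classes} contains the proof of Theorem \ref{thm: rank}, and section \ref{sec: covers} contains the proofs of Theorems \ref{thm: unramified} and \ref{thm: half}.

\section{From polynomials to fields}\label{sec: fields}

Write $\|f\|$ for the largest absolute value of a coefficient of $f$. A \emph{real model} is a monic $F_\infty\in\R[x]$ of degree $n$ with distinct non-zero roots, exactly $r_1$ of which are real. Given a real model, continuity of roots provides $\delta>0$ and $c>1$ with the following property. If $H>0$, and $f\in\R[x]$ has degree at most $n$ and satisfies
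\begin{equation}\label{eq: close}
\|f-HF_\infty\|\leq \delta H,
\end{equation}
then $f$ has $n$ distinct roots, all with absolute value in $[c^{-1},c]$. Moreover exactly $r_1$ of them are real, and each real root is within distance $1$ of a real root of $F_\infty$.

Counting polynomials and then dividing by the number that define any one field is a standard approach; see Ellenberg and Venkatesh \cite{EV}. The next result is a variant of the multiplicity bound of Lemke Oliver and Thorne \cite{LT}, in which both extreme coefficients are fixed.

\begin{Proposition}\label{prop: fields}
Let $\mathcal P$ be a set of polynomials in $\Z[x]$ of degree $n$ that have Galois group $S_n$ and satisfy \eqref{eq: close}. Suppose that the pair consisting of the leading and constant coefficients takes at most $J$ values on $\mathcal P$. Then $\mathcal P$ defines $\gg \#\mathcal P/(JH^{\epsilon})$ distinct fields. Each has signature $(r_1,r_2)$ and discriminant $\ll H^{2n-2}$ in absolute value.
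\end{Proposition}

\begin{proof}
The signature is determined by \eqref{eq: close}. The field $\Q[x]/(f)$ has an order of discriminant $\disc f$ (see \cite{BM}), and $|\disc f|\ll H^{2n-2}$.

Fix a field $K$, a leading coefficient $u$ and a constant coefficient $v$, so that $0<|uv|\ll H^2$. A polynomial with these data is determined by any root $\alpha\in K$. Both $u\alpha$ and $v/\alpha$ are algebraic integers, so $(u\alpha)$ is an integral ideal dividing $(uv)$. If $e_\p$ denotes the ramification index, the number of such ideals is
\[
\prod_{p^a\| uv}\ \prod_{\p\mid p}(ae_\p+1)\leq \prod_{p^a\| uv}(a+1)^n\ll H^\epsilon .
\]
If $\alpha$ and $\alpha'$ give the same ideal then $\alpha/\alpha'$ is an algebraic integer of degree at most $n$ whose conjugates all have absolute value at most $c^2$. The number of these is bounded in terms of $n$ and $c$. Hence $K$ arises from $\ll JH^\epsilon$ elements of $\mathcal P$, uniformly in $K$.
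\end{proof}

\section{Polynomials over finite fields}\label{sec: local}

\begin{Lemma}\label{lem: Weil}
Fix integers $e\geq2$ and $b\geq 1$. Let $q\equiv1\pmod e$ be a sufficiently large prime, let $a_1,\dots,a_b\in\F_q$ be distinct, and let $w_1,\dots,w_b$ be classes in $W:=\F_q^\times/\F_q^{\times e}$. For each $d$ with $1\leq d\leq n$ there are at least $n$ monic irreducible $P\in\F_q[x]$ of degree $d$ with $P(a_i)\in w_i$ for all $i$.
\end{Lemma}

\begin{proof}
Let $N$ be the norm from $\F_{q^d}$ to $\F_q$ and let $\chi$ be a character of $\F_q^\times$ of order $e$. Then $\chi\circ N$ also has order $e$. The number of $z\in\F_{q^d}$ with $N(a_i-z)\in w_i$ for all $i$ is
\[
\frac1{e^b}\sum_{0\leq m_1,\dots,m_b<e}\ \prod_i\chi(w_i)^{-m_i}
\sum_{z\neq a_1,\dots,a_b}(\chi\circ N)\bigg(\prod_i(a_i-z)^{m_i}\bigg).
\]
Unless every $m_i=0$, the polynomial in $z$ is not an $e$th power over $\overline{\F}_q$, and the inner sum is $O(q^{d/2})$ by Weil's bound \cite[Theorem 11.23]{IK}. So the count is $q^d/e^b+O(q^{d/2})$. Only $O(q^{d/2})$ elements lie in a proper subfield. The minimal polynomial $P$ of any other such $z$ has degree $d$ and satisfies $P(a_i)=N(a_i-z)$.
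\end{proof}

Call $F\in\F_q[x]$ \emph{admissible} if it is monic and squarefree of degree $n$, and each $F(a_i)$ is a non-zero $e$th power.

\begin{Corollary}\label{cor: local}
With $q$ and $a_1,\dots,a_b$ as in Lemma \ref{lem: Weil}, the following hold.
\begin{enumerate}[{\rm (a)}]
\item Every partition of $n$ is the factorization type of an admissible polynomial.
\item Every $\xi\in\F_q\setminus\{a_1,\dots,a_b\}$ is a root of an admissible polynomial.
\item For each $j$ there exists $\xi\in\F_q\setminus\{a_1,\dots,a_b\}$ such that $a_j-\xi$ generates $W$, and $a_i-\xi$ is an $e$th power for all $i\neq j$.
\end{enumerate}
\end{Corollary}

\begin{proof}
For (a), multiply distinct irreducibles of the required degrees, taking every $w_i$ trivial. For (b), multiply $x-\xi$ by $n-1$ further distinct linear polynomials. For one of them take $w_i$ to be the class of $(a_i-\xi)^{-1}$, and for the others take every $w_i$ trivial. Part (c) follows from the case $d=1$.
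\end{proof}

We will use Jordan's theorem that a subgroup of a finite group which meets every conjugacy class is the whole group. Suppose that $f\in\Z[x]$ has degree $n$, and that each partition of $n$ is the factorization type of a squarefree reduction of $f$. Then the Galois group of $f$ contains every cycle type, so it is $S_n$.

\section{Creating ideal classes}\label{sec: classes}

In this section we prove Theorem \ref{thm: rank}. Put
\[
k:=r_1+r_2-1+\rho,\qquad P(x):=\prod_{i=0}^{k-1}(x-i),\qquad D:=(k-1)!.
\]
Then $2\leq k\leq n$, and $P'(i)$ divides $D$ for $0\leq i<k$.

\subsection{The family}
For $\mathbf y=(y_0,\dots,y_k)$ and $\mathbf g=(g_0,\dots,g_{n-k-1})$, where $\mathbf g$ is empty if $k=n$, define
\begin{equation}\label{eq: family}
f_{\mathbf y,\mathbf g}(x):=\sum_{i=0}^{k-1}\frac{y_i^\ell\,P(x)}{P'(i)(x-i)}
+P(x)\bigg(y_k^\ell x^{n-k}+\sum_{j=0}^{n-k-1}g_jx^j\bigg).
\end{equation}
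This polynomial has leading coefficient $y_k^\ell$, and takes the value $y_i^\ell$ at $i$ for $0\leq i<k$. Conversely, over any field in which $D\neq0$, every polynomial of degree $n$ with these properties has the form \eqref{eq: family}. We impose four sets of conditions on integer parameters $\mathbf y$ and $\mathbf g$.

\smallskip
\emph{Integrality.} We require each $y_i\equiv1\pmod D$. The Lagrange basis polynomials sum to $1$, so this implies that $f_{\mathbf y,\mathbf g}\in\Z[x]$.

\smallskip
\emph{Auxiliary primes.} Choose distinct large primes $q\equiv 1\pmod{2\ell}$ with $q>n$: one for each partition of $n$, and $k$ more, called $q_0,\dots,q_{k-1}$. Apply Corollary \ref{cor: local} with $e=\ell$ and the points $0,\dots,k-1$. At the prime attached to a partition, choose an admissible $F_q$ of that factorization type. At $q_j$, choose $\xi_j$ as in part (c), with $j-\xi_j$ as the generator, and an admissible $F_{q_j}$ vanishing at $\xi_j$.

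Each $F_q$ has the form \eqref{eq: family} over $\F_q$, with every $y_i\neq0$. We require $(\mathbf y,\mathbf g)$ to lie in one corresponding residue class modulo $q$, so that $f_{\mathbf y,\mathbf g}\equiv F_q\pmod q$. In particular $f_{\mathbf y,\mathbf g}$ has Galois group $S_n$.

\smallskip
\emph{Size.} Choose a real model $F_\infty$ whose real roots are all negative. It is positive on $[0,\infty)$, so $F_\infty=f_{\mathbf y^\infty,\mathbf g^\infty}$ for some real parameters with each $y_i^\infty>0$. Let $H$ be large and put $T:=H^{1/\ell}$. We require
\[
|y_i-Ty_i^\infty|\leq\eta T\quad\text{ and }\quad |g_j-Hg_j^\infty|\leq \eta H
\]
for all $i$ and $j$, where $\eta>0$ is small and fixed. Since $f_{T\mathbf y,H\mathbf g}=Hf_{\mathbf y,\mathbf g}$ identically, this implies \eqref{eq: close}. It also implies that each $y_i\asymp T$.

\smallskip
\emph{Primality.} We require each $y_i$ to be prime.

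\smallskip
Each parameter is restricted separately to an interval and to a residue class with fixed modulus, and the classes of the $y_i$ are invertible. By the prime number theorem for arithmetic progressions, the number of polynomials obtained is
\begin{equation}\label{eq: count}
\asymp H^{n-k}(T/\log T)^{k+1}.
\end{equation}

Call one of these polynomials $f$ \emph{good} if the $y_i$ are distinct, if $y_i\nmid f'(i)$ for $0\leq i<k$, and if $y_k$ does not divide the coefficient $c_{n-1}$ of $x^{n-1}$.

\begin{Lemma}\label{lem: good}
All but a proportion $O((\log T)/T)$ of these polynomials are good.
\end{Lemma}

\begin{proof}
This is clear for the condition that the $y_i$ be distinct. For each of the other conditions we fix all but one of the parameters. Note that the primes $y_i$ divide neither $D$ nor any auxiliary prime when $H$ is large.

Suppose that $k<n$. Then $f'(i)$ is $P'(i)g_0$ plus terms independent of $g_0$, so $y_i\mid f'(i)$ confines $g_0$ to one class modulo $y_i$. Similarly $c_{n-1}$ is $g_{n-k-1}$ plus a multiple of $y_k^\ell$, so $y_k\mid c_{n-1}$ confines $g_{n-k-1}$ to one class modulo $y_k$. Each event has proportion $O(1/T)$.

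Suppose that $k=n$. Then $f'(i)$ is $P'(i)y_k^\ell$ plus terms independent of $y_k$. So $y_i\mid f'(i)$ confines $y_k$ to at most $\ell$ classes modulo $y_i$, and hence to $O(1)$ values. Similarly $c_{n-1}$ is $y_0^\ell/P'(0)$ plus terms independent of $y_0$, so $y_k\mid c_{n-1}$ leaves $O(1)$ values of $y_0$. Each event has proportion $O((\log T)/T)$.
\end{proof}

\subsection{The class group}
Let $f$ be good, let $\alpha$ be a root of $f$, and put $K:=\Q(\alpha)$.

\begin{Lemma}\label{lem: ideals}
There are prime ideals $\p_0,\dots,\p_k$ of $K$ such that $(i-\alpha)=(\p_i\p_k^{-1})^\ell$ for $0\leq i<k$.
\end{Lemma}

\begin{proof}
Let $p$ be a prime and let $v$ be the valuation on $\overline{\Q}_p$ with $v(p)=1$. Summing over the roots $\beta\in\overline{\Q}_p$ of $f$, we have
\begin{equation}\label{eq: valuations}
\sum_\beta v(i-\beta)=\ell\,v(y_i)-\ell\,v(y_k).
\end{equation}

If $p\neq y_k$ then every $\beta$ is integral. So every term in \eqref{eq: valuations} vanishes unless $p=y_i$. In that case $i$ is a simple root of $f$ modulo $p$. Exactly one $\beta$ therefore has $v(i-\beta)>0$. It lies in $\Z_p$ by Hensel's lemma, and $v(i-\beta)=\ell$. This root defines $\p_i$.

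If $p=y_k$ then the leading coefficient has valuation $\ell$ and $c_{n-1}$ is a unit. The Newton polygon shows that exactly one root is not integral, and that this root lies in $\Q_p$ and has valuation $-\ell$. It defines $\p_k$. By \eqref{eq: valuations}, $i-\beta$ is a unit for every other root.
\end{proof}

\begin{Proposition}\label{prop: classes}
The group $\Cl(K)$ has a subgroup isomorphic to $(\Z/\ell\Z)^\rho$.
\end{Proposition}

\begin{proof}
Let $C$ be the subgroup generated by the classes of $\mathfrak a_i:=\p_i\p_k^{-1}$ for $0\leq i<k$. It is killed by $\ell$, by Lemma \ref{lem: ideals}. So it suffices to show that $C^{\ell/\lambda}$ has dimension at least $\rho$ over $\F_\lambda$, for each prime $\lambda$ dividing $\ell$.

We claim that the map
\[
\phi:\F_\lambda^k\to K^\times/\{\pm1\}K^{\times\lambda},\qquad \mathbf m\mapsto\prod_i(i-\alpha)^{m_i},
\]
is injective. Suppose that the product is $\pm\beta^\lambda$ with $\beta\in K^\times$. The simple root $\xi_j$ of $f$ modulo $q_j$ gives an embedding $K\to\Q_{q_j}$, under which $i-\alpha$ is a unit with residue $i-\xi_j$. Now $-1$ and the $i-\xi_j$ with $i\neq j$ are $\ell$th powers in $\F_{q_j}$, while $j-\xi_j$ generates the cyclic group $\F_{q_j}^\times/\F_{q_j}^{\times\ell}$ of order $\ell$. Hence $\lambda\mid m_j$ for each $j$, as claimed.

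Next consider the surjection
\[
\psi:\F_\lambda^k\to C^{\ell/\lambda},\qquad \mathbf m\mapsto\prod_i[\mathfrak a_i]^{m_i\ell/\lambda}.
\]
If $\mathbf m\in\ker\psi$ then $\prod_i\mathfrak a_i^{m_i\ell/\lambda}=(\beta)$ for some $\beta\in K^\times$, so $\prod_i(i-\alpha)^{m_i}$ is a unit times $\beta^\lambda$. Thus $\phi$ embeds $\ker\psi$ in the image of the unit group.

The field $K$ is not Galois over $\Q$ and has no proper subfield other than $\Q$, so its only roots of unity are $\pm1$. Dirichlet's unit theorem now gives $\dim\ker\psi\leq r_1+r_2-1$. Therefore $\dim C^{\ell/\lambda}\geq k-(r_1+r_2-1)=\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: rank}]
Apply Proposition \ref{prop: fields} to the good polynomials. Their leading and constant coefficients are $y_k^\ell$ and $y_0^\ell$, so we may take $J\ll T^2$. By \eqref{eq: count} and Lemma \ref{lem: good} they define
\[
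\gg H^{\,n-k+(k-1)/\ell-2\epsilon}
\]
distinct fields, and Proposition \ref{prop: classes} applies to each of them. These fields lie in $\mathcal F(X)$ if $H$ is a sufficiently small constant times $X^{1/(2n-2)}$. The result follows since $n-k=r_2+1-\rho$ and $k-1=r_1+r_2+\rho-2$.
\end{proof}

\section{Creating unramified extensions}\label{sec: covers}

\subsection{Fibers of a split cover}
Let $Y\to\PP^1_\Q$ be a split $G$-cover with $b$ branch points, and let $e$ be the exponent of $G$. After a change of coordinate we may assume that the split fiber lies above $\infty$, and that the branch points are the roots of a monic squarefree $B\in\Z[x]$ of degree $b$ with $B(0)\neq0$.

If $K$ is a number field and $\alpha\in K$ satisfies $B(\alpha)\neq0$, the fiber $Y_\alpha$ is a $G$-torsor over $K$. We use three standard facts about it. In each, the constants depend only on the cover, and not on $K$ or $\alpha$.

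\begin{enumerate}[{\rm (i)}]
\item There is a finite set of primes $S$ with the following property. If $\p$ is a prime of $K$ not above $S$, then $Y_\alpha$ is unramified at $\p$ whenever $v_\p(\alpha)<0$ or $e\mid v_\p(B(\alpha))$. This follows from Abhyankar's lemma at primes of good reduction; see Beckmann \cite[Proposition 4.2]{Be}.

\item For each place $p\leq\infty$ of $\Q$ there is a constant $T_p$ such that $Y_\alpha$ splits completely at every place above $p$ at which $|\alpha|_p>T_p$. Indeed, the $|G|$ rational points above $\infty$ give $|G|$ local sections of the cover. These are power series in $1/x$ with rational coefficients and positive radius of convergence.

\item For each conjugacy class of $G$ and each sufficiently large prime $q$, there exists $\xi\in\F_q$ with $B(\xi)\neq0$ whose Frobenius in the reduced cover lies in that class. This is the Chebotarev theorem for function fields \cite[Chapter 6]{FJ}, applied to a geometrically connected cover. If $\alpha$ reduces to $\xi$ at a prime of $K$ with residue field $\F_q$, then the Frobenius of $Y_\alpha$ at that prime lies in the same class.
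\end{enumerate}

Enlarge $S$ to contain the primes up to $b$ and the primes dividing $B(0)\disc B$. The next lemma turns (i) into a condition on polynomials.

\begin{Lemma}\label{lem: unramified}
Let $f\in\Z[x]$ have a root $\alpha$ with $B(\alpha)\neq0$, and suppose that $f\equiv h^e\pmod B$ for some $h\in\Z[x]$. Let $p\notin S$, and suppose that no root of $B$ in $\overline{\F}_p$ is a root of both $f$ and $f'$. Then $Y_\alpha$ is unramified at every prime of $\Q(\alpha)$ above $p$.
\end{Lemma}

\begin{proof}
Embed $\Q(\alpha)$ in $\overline{\Q}_p$, with valuation $v$ normalized by $v(p)=1$. By (i) we may assume that $v(\alpha)\geq0$ and $v(B(\alpha))>0$. Since $B$ is separable modulo $p$, it has exactly one root $\theta$ with $v(\alpha-\theta)>0$, and $\Q_p(\theta)/\Q_p$ is unramified.

The reduction of $\theta$ is a root of $f$, so $f'(\theta)$ is a unit by hypothesis. Expanding $f(\alpha)=0$ about $\theta$ gives
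\[
v(B(\alpha))=v(\alpha-\theta)=v(f(\theta))=e\,v(h(\theta))\in e\Z .
\]
The corresponding valuation $v_\p$ is an integer multiple of $v$, so (i) applies.
\end{proof}

\subsection{One polynomial with the right local behavior}
Let $M$ be a high power of the product of the primes in $S$. If $f\equiv1\pmod M$ has degree $n$, then each root $\alpha$ satisfies $|\alpha|_p^n\geq|M|_p^{-1}$ for $p\in S$. We take $M$ so that this implies $|\alpha|_p>T_p$ for all $p\in S$.

Choose distinct large primes $q\notin S$, with $q\equiv1\pmod e$, modulo which $B$ splits completely. We need one for each partition of $n$ and one for each conjugacy class of $G$. Apply Corollary \ref{cor: local} with $a_1,\dots,a_b$ the roots of $B$ modulo $q$. For a partition, choose an admissible $F_q$ of that factorization type. For a conjugacy class, choose $\xi$ as in (iii) and an admissible $F_q$ vanishing at $\xi$. Put $N:=M\prod q$.

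Choose a real model $F_\infty$ that is coprime to $B$, and whose real roots are less than $-T_\infty-1$ and less than every real root of $B$.

\begin{Lemma}\label{lem: seed}
There exist $f_*,\gamma\in\Z[x]$ and $Z>0$, with $\deg f_*=n$, such that
\begin{enumerate}[{\rm (a)}]
\item $f_*\equiv\gamma^e\pmod B$, and the resultant $R$ of $B$ and $\gamma$ is non-zero and coprime to $N$;
\item $f_*\equiv1\pmod M$, and $f_*\equiv F_q\pmod q$ for each auxiliary prime $q$;
\item $\|f_*-ZF_\infty\|\leq\delta Z/2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $\rem$ for the remainder on division by $B$. The polynomial $F_\infty$ is positive at the real roots of $B$, so it is an $e$th power in $\R[x]/(B)$. Likewise $F_q$ is the $e$th power of a unit in $\F_q[x]/(B)$. We may therefore write
\[
F_\infty=\rem(\gamma_\infty^e)+Bg_\infty\quad\text{ and }\quad F_q=\rem(\gamma_q^e)+Bg_q ,
\]
where $\gamma_\infty$ and $\gamma_q$ have degree less than $b$, and $g_\infty$ and $g_q$ have degree $n-b$.

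By the Chinese Remainder Theorem there are $\gamma,g\in\Z[x]$, with $\deg\gamma<b$ and $\deg g\leq n-b$, such that
\[
(\gamma,g)\equiv(1,0)\pmod M,\qquad (\gamma,g)\equiv(\gamma_q,g_q)\pmod q\ \text{ for each } q,
\]
and
\[
\|\gamma-Z^{1/e}\gamma_\infty\|\leq N,\qquad \|g-Zg_\infty\|\leq N .
\]
Put $f_*:=\rem(\gamma^e)+Bg$. Then (b) holds. So does (a), because $\gamma$ is coprime to $B$ modulo every prime dividing $N$. Finally $\|f_*-ZF_\infty\|\ll Z^{1-1/e}$, which gives (c) for large $Z$.
\end{proof}

\subsection{Many polynomials}
We now multiply $f_*$ by a large $e$th power and add multiples of $xB(x)$. The added terms preserve the class modulo $B$ and both extreme coefficients.

\begin{proof}[Proof of Theorem \ref{thm: unramified}]
Fix $f_*$, $\gamma$, $Z$ and $R$ as in Lemma \ref{lem: seed}, and fix a prime $Q\equiv1\pmod N$. Let $S'$ be the set of primes dividing $QR$. None of them divides $N$. For a large integer $j$ put $t:=Q^{je}$ and $H:=tZ$, and consider
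\[
f:=tf_*+xB(x)w(x),\qquad w\in\Z[x],\quad \deg w\leq n-b-2,\quad \|w\|\leq\eta t .
\]
If $\eta>0$ is small and fixed then \eqref{eq: close} holds. We also have
\begin{equation}\label{eq: power}
f\equiv(Q^j\gamma)^e\pmod B .
\end{equation}

We impose two congruence conditions on $w$. First we require $w\equiv0\pmod N$, so that $f\equiv f_*\pmod N$. Next let $p\in S'$. For each root $\theta$ of $B$ in $\overline{\F}_p$ we have
\[
f'(\theta)=tf_*'(\theta)+\theta B'(\theta)w(\theta).
\]
Since $p\notin S$, we have $\theta B'(\theta)\neq0$ and $p>b$. So there is a constant $w_p\in\F_p$ such that $f'(\theta)\neq0$ for all $b$ roots $\theta$ whenever $w\equiv w_p\pmod p$. We require this congruence for each $p\in S'$. The combined modulus is independent of $j$, so $\gg H^{n-b-1}$ polynomials remain.

Each such $f$ has Galois group $S_n$, by its reductions at the primes attached to partitions. Let $\alpha$ be a root and put $K:=\Q(\alpha)$. Since $n>b$, we have $B(\alpha)\neq0$. We check that $Y_\alpha$ is unramified everywhere.

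At the real places, and at the places above $S$, it splits completely by (ii) and our choices of $F_\infty$ and $M$. At all other primes we apply Lemma \ref{lem: unramified}, using \eqref{eq: power}. Its hypothesis holds for $p\in S'$ by the choice of $w_p$. For $p\notin S\cup S'$ it holds because $p\nmid QR$, so that $f$ and $B$ have no common root modulo $p$.

For each conjugacy class of $G$, the simple root $\xi$ of $f$ modulo the corresponding $q$ gives a prime of $K$ of degree one. By (iii), the Frobenius there lies in that class. The Galois group of a connected component of $Y_\alpha$ therefore meets every conjugacy class of $G$, and so equals $G$ by Jordan's theorem. Thus $Y_\alpha$ is connected, and defines an unramified $G$-extension of $K$.

For a given $j$, all of these polynomials have the same leading and constant coefficients. Proposition \ref{prop: fields}, with $J=1$, gives $\gg H^{n-b-1-\epsilon}$ distinct fields of discriminant $\ll H^{2n-2}$. The possible values of $H$ form a geometric progression, so we can choose $H\asymp X^{1/(2n-2)}$ with all of these fields in $\mathcal F(X)$. The result follows since
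\[
\frac{n-b-1}{2n-2}=\frac12-\frac b{2n-2}. \qedhere
\]
\end{proof}

\subsection{Abelian groups}

\begin{proof}[Proof of Theorem \ref{thm: half}]
We construct a split $A$-cover with $b(A)$ branch points, by the classical method of tori (compare \cite[\S4.2]{Se}).

Let $m>1$ be a prime power and let $\zeta$ be a primitive $m$th root of unity. Let $\mathbb T$ be the Weil restriction of $\mathbb G_m$ from $\Q(\zeta)$ to $\Q$. Its character lattice has as a basis the embeddings $\sigma_j:\zeta\mapsto\zeta^j$, for $j\in(\Z/m\Z)^\times$. Let $j^*\in\{1,\dots,m-1\}$ be the inverse of $j$ modulo $m$, and adjoin $\frac1m\sum_jj^*\sigma_j$ to this lattice.

The new lattice is Galois stable. Its quotient by the old one is cyclic of order $m$, and $\sigma_a$ acts on the quotient as multiplication by $a$. So it defines an isogeny $\mathbb T'\to\mathbb T$ over $\Q$ whose kernel is the constant group $\Z/m\Z$. Pulling back along $x\mapsto1-\zeta/x$ gives a $\Z/m\Z$-cover of $\PP^1_\Q$, which over $\overline{\Q}$ has the equation
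\[
z^m=\prod_j(1-\zeta^j/x)^{j^*}.
\]
Its fiber above $\infty$ is the kernel of the isogeny, so it is split. The cover is totally ramified above the $\varphi(m)$ points $\zeta^j$, and hence is geometrically connected. The only other possible branch point is $0$, which occurs exactly when $m\nmid\sum_jj^*$, that is, when $m=2$. So there are $\max\{2,\varphi(m)\}$ branch points.

Take one such cover for each cyclic factor of $A$, and translate them by integers so that their branch loci are disjoint. The normalized fiber product is geometrically connected, since its inertia groups generate $A$. It is therefore a split $A$-cover with $b(A)$ branch points.

Theorem \ref{thm: unramified} now gives the required number of fields $K$ with an everywhere unramified $A$-extension. By class field theory $A$ is a quotient of the finite abelian group $\Cl(K)$, and so it is also isomorphic to a subgroup.
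\end{proof}

\end{document}
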